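\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{Mod}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}

\title[Combinatorial uniformization of manifolds]{Combinatorial uniformization in all dimensions and Kleiner's conjecture for manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
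\subjclass[2020]{30L10, 28A78, 51F99, 53C23}

\begin{document}

\begin{abstract}
Let $X$ be a closed $n$-manifold, $n\geq 2$, with a doubling and linearly locally contractible metric. We prove that $X$ is quasisymmetric to an Ahlfors $n$-regular Loewner space if and only if the combinatorial $n$-moduli of its annuli are uniformly bounded. No self-similarity is assumed. This is a counterpart, in every dimension, of the two-dimensional uniformization theorems of Cannon and of Bonk--Kleiner.

It follows that Kleiner's conjecture on the Combinatorial Loewner Property holds for $n$-manifolds at the exponent $n$. We also show that the restriction on the exponent is needed: for each $n\geq3$, there is a counterexample to the conjecture homeomorphic to $S^2\times T^{n-2}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Loewner metrics and Kleiner's conjecture}
Many spaces, such as boundaries of hyperbolic groups, carry a metric that is well defined only up to quasisymmetry. One would like to find a good metric in this class. The usual goal is an Ahlfors regular metric with the Loewner property of Heinonen--Koskela \cite{HK}, since much of Euclidean quasiconformal analysis is then available.

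A necessary condition is the \emph{Combinatorial Loewner Property} (CLP), a pair of bounds for the moduli of curve families in finite approximations of the space. Kleiner proposed that for self-similar spaces this is the only condition.

\begin{conjecture}[Kleiner {\cite[Conjecture 7.5]{Kl}}]\label{conj}
Every approximately self-similar space with the CLP is quasisymmetric to an Ahlfors regular Loewner space.
\end{conjecture}

The recent results on this conjecture have been mostly negative. Anttila and Eriksson-Bique \cite{AEB1} found one-dimensional counterexamples. David and Eriksson-Bique \cite{DEB} then asked what happens in higher dimensions. They showed that if the conjecture held for a certain two-dimensional ``pillow space'', then there would be a plane of analytic dimension one. Products of Sierpi\'nski carpets were shown to be counterexamples in \cite{AEB2}, and the carpet itself in \cite{CJQ}. None of these spaces is a manifold, and \cite[Section 1.1]{AEB2} asks for manifolds on which the problem can be decided.

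\subsection{Uniformization from combinatorial modulus}
There is one setting in which combinatorial bounds are known to produce an optimal metric in general. Bonk and Kleiner \cite[Theorem 11.1]{BK02} proved that a doubling, linearly locally connected $2$-sphere whose annuli have bounded combinatorial $2$-modulus is quasisymmetric to the round sphere. This is a metric relative of Cannon's combinatorial Riemann mapping theorem \cite{Ca}. Both proofs are planar, and both construct a map to the standard surface. In dimension three no such map need exist: Semmes \cite{Se2} found Ahlfors $3$-regular, linearly locally contractible $3$-spheres with no quasisymmetric parametrization. The reasonable target in higher dimensions is therefore an Ahlfors $n$-regular metric.

In a general space, one can build an Ahlfors $p$-regular metric when the combinatorial $p$-moduli of annuli \emph{tend to zero} \cite{KL,CP}. Those constructions lose a constant factor at each step and use the decay to pay for it. At the exponent of the CLP the moduli do not decay, and this is the difficulty that we have to overcome.

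\subsection{New results}
Write $\Gamma(x,r)$ for the family of curves that join the closed ball of radius $r$ about $x$ to the complement of the open ball of radius $2r$. Write $\Mod_n(\Gamma,s)$ for the combinatorial $n$-modulus of $\Gamma$ at mesh $s$. Definitions are in Section \ref{sec:prelim}. Manifolds are topological and connected, and need not be orientable or triangulable.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $(X,d)$ be a doubling, linearly locally contractible metric space homeomorphic to a closed $n$-manifold. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is quasisymmetric to an Ahlfors $n$-regular $n$-Loewner space.
\item $X$ has the CLP with exponent $n$.
\item There is a constant $K$ such that $\Mod_n(\Gamma(x,r),s)\leq K$ for all $x\in X$ and $r,s>0$.
\end{enumerate}
If \textup{(iii)} holds, then the distortion function and the Ahlfors regularity constant in \textup{(i)} depend only on $n$, $K$, and the doubling and contractibility constants.
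\end{theorem}

The new implication is (iii)$\Rightarrow$(i). Together with Theorem \ref{thm:semmes} below, it shows that (iii) holds exactly when the Ahlfors regular conformal dimension of $X$ equals $n$ and is attained.

\begin{corollary}\label{cor:kleiner}
Conjecture \ref{conj} holds for every closed $n$-manifold, $n\geq2$, that has the CLP with exponent $n$.
\end{corollary}

At larger exponents the conjecture fails, even for manifolds.

\begin{theorem}\label{thm:example}
For every $n\geq3$ there is an approximately self-similar metric on $S^2\times T^{n-2}$ that has the CLP with some exponent $Q>n$ and is not quasisymmetric to any Ahlfors regular Loewner space.
\end{theorem}

A surface can have the CLP only with exponent $2$; see \cite[Appendix A.2]{HP}. Thus, for $n\geq2$, Conjecture \ref{conj} holds for all closed $n$-manifolds if and only if $n=2$.

\subsection{Organization of the paper and outline of the proof}
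Section \ref{sec:prelim} contains background. After that we work on one fine graph approximating $X$, with estimates independent of the mesh. We look for a finite family of functions with the following property: the total $n$-energy of the family near a ball is controlled by the oscillations of the family along \emph{any} path crossing that ball. The total energy is then a metric doubling measure in the sense of David--Semmes \cite{DS}, and it defines the metric. (For the connection between energy measures and optimal metrics, see Murugan--Shimizu \cite{MS}.)

Section \ref{sec:tame} introduces \emph{tame} functions, which behave like $n$-harmonic functions. Near a ball on which a tame function $f$ oscillates, we complete $f$ to a map $(f,\psi_2,\dots,\psi_n)$ of controlled energy that covers a cube in $\R^n$. This degree argument is in the spirit of Semmes \cite{Se1}. It is the only step of the construction that uses the manifold structure.

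In Section \ref{sec:charts} we push the energy of this map forward to $\R^n$ and compare it with Lebesgue measure. We find a set, carrying a definite part of the energy of $f$, near which the map collapses no path at all but boundedly many scales. The argument borrows from the bi-Lipschitz decomposition theorems of Jones \cite{Jo} and David \cite{Da}, and from Reshetnyak's proof that quasiregular maps are light \cite{Re}. Those results start from a regular measure on the domain, which is the object that we must construct.

In Section \ref{sec:dominate} we deduce a Carleson packing estimate. It shows that the energy of one tame function is controlled, at all scales at once, by the oscillations of a family of new tame functions whose total energy is larger by only a bounded factor. The new functions have energy of their own, so we multiply them by a small constant and repeat, as in Rubio de Francia's iteration. Section \ref{sec:proof} sums the resulting geometric series and proves Theorem \ref{thm:main} and Corollary \ref{cor:kleiner}.

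Section \ref{sec:example} proves Theorem \ref{thm:example}. The idea of using a product comes from \cite{AEB2}. Our two factors are different, and we obtain the CLP by tuning a snowflake exponent on one of them.

\subsection{Remarks on other spaces}
The proof of Theorem \ref{thm:main} needs the exponent of the energy to equal the dimension in which the degree argument takes place. It therefore says nothing about the pillow space of \cite{DEB} or the Menger sponge. We also do not characterize the $n$-manifolds that are quasisymmetric to a $Q$-Loewner space with $Q>n$.

\section{Notation, background, and preliminaries}\label{sec:prelim}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. A \emph{dyadic} number is an integer power of $2$. In Sections \ref{sec:tame} and \ref{sec:charts}, $\R^k$ carries the maximum norm, and $|A|$ is the Lebesgue measure of a set $A$.

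\subsection{Metrics and measures}
Open balls in $X$ are denoted $B_X(x,r)$. The space is \emph{doubling} if there are $C$ and $\beta$ such that a $\rho$-separated subset of a ball of radius $r\geq\rho$ has at most $C(r/\rho)^\beta$ points. It is \emph{linearly locally contractible}, with constant $L\geq1$, if $B_X(x,r)$ is contractible inside $B_X(x,Lr)$ whenever $r\leq \diam(X)/L$. Both properties are invariant under quasisymmetries, for which we refer to \cite{He}. A \emph{$Q$-Loewner space}, $Q>1$, is a complete Ahlfors $Q$-regular space with a $(1,Q)$-Poincar\'e inequality. A compact space $X$ is \emph{approximately self-similar} if there is $L_0$ such that every rescaled ball $(B_X(x,r),d/r)$, $r\leq\diam X$, is $L_0$-bi-Lipschitz to an open subset of $X$.

We use two known results. For the first, see \cite{DS} and \cite[Chapter 14]{He}.

\begin{lemma}\label{lem:DS}
Let $(X,d)$ be compact and connected. Suppose that a doubling measure $\mu$ and a metric $\hat d$ on $X$ satisfy
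\begin{equation}\label{eq:DS}
\hat d(x,y)^Q\approx\mu(B_X(x,d(x,y)))\qquad\text{for all }x,y\in X.
\end{equation}
Then $\hat d$ is Ahlfors $Q$-regular and the identity $(X,d)\to(X,\hat d)$ is quasisymmetric, quantitatively. Conversely, every such metric $\hat d$ satisfies \eqref{eq:DS} with $\mu$ its Hausdorff $Q$-measure.
\end{lemma}

\begin{theorem}[Semmes {\cite[Theorem B.10]{Se1}}]\label{thm:semmes}
An Ahlfors $n$-regular, linearly locally contractible closed $n$-manifold, $n\geq2$, is $n$-Loewner.
\end{theorem}

Semmes assumes orientability. The general case follows by passing to the orientation cover, which is isometric to the manifold on all sufficiently small balls.

\subsection{Combinatorial modulus}
For each $s>0$ fix a maximal $s$-separated set $V^s\subset X$. For a family $\Gamma$ of curves, let
\[
\Mod_p(\Gamma,s)=\inf\sum_{v\in V^s}\rho(v)^p,
\]
where the infimum is over all $\rho\geq0$ such that $\sum\{\rho(v):B_X(v,s)\cap\gamma\neq\emptyset\}\geq1$ for each $\gamma\in\Gamma$. Such $\rho$ are called \emph{admissible}. In a doubling space, other standard choices of approximation change this quantity by a bounded factor \cite{BoK}.

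For disjoint continua $A,A'$, let $\Gamma(A,A')$ be the family of curves joining them, and let $\Delta=\dist(A,A')/\min(\diam A,\diam A')$. A compact, arcwise connected, doubling space has the \emph{CLP with exponent $Q>1$} if there are positive increasing functions $\phi_1,\phi_2$ on $(0,\infty)$, with $\phi_2(0+)=0$, such that
\[
\phi_1(1/\Delta)\leq\Mod_Q(\Gamma(A,A'),s)\leq\phi_2(1/\Delta)
\]
whenever $s\leq\min(\diam A,\diam A')$. A compact space quasisymmetric to a $Q$-Loewner space has the CLP with exponent $Q$ \cite[Theorem 2.6]{BoK}. The exponent of the CLP is the conformal dimension, so it is unique \cite{BoK,EB}.

\subsection{Graphs and energy}\label{subsec:graphs}
From here through Section \ref{sec:dominate}, $X$ satisfies the hypotheses of Theorem \ref{thm:main} and condition (iii), and $\diam X=1$. The \emph{data} are $n$, $K$, $L$ and the doubling constants. Constants depend only on the data unless we indicate otherwise. They never depend on the mesh.

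Fix a small $s>0$ and put $V=V^s$. Make $V$ a graph by declaring $u\sim v$ if $0<d(u,v)\leq4s$. This graph has bounded degree. Connectedness of subsets of $V$ refers to the graph, while distances and diameters refer to $d$. We write
\[
B(x,r)=\{v\in V:d(v,x)\leq r\}.
\]
Two points $u\neq v$ of $X$ are joined by a curve in $B_X(u,2Ld(u,v))$, and the vertices within $s$ of a curve form a connected set. Hence $V$ is connected, and any two points of $B(x,r)$ are joined by a path in $B(x,10Lr)$.

The \emph{energy measure} and the \emph{energy} of $f\colon V\to\R$ are
\[
\mu_f(v)=\sum_{u\sim v}|f(u)-f(v)|^n,\qquad \cE(f)=\mu_f(V).
\]
Put $\osc(f,E)=\max_Ef-\min_Ef$. Given a measure $\nu$ on $V$, the \emph{$\nu$-length} of an edge $uv$ is $\nu(u)^{1/n}+\nu(v)^{1/n}$, and the $\nu$-length of a path is the sum over its edges. The oscillation of $f$ on a path is at most its $\mu_f$-length.

\begin{lemma}\label{lem:cutoff}
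There is a constant $C_0$ such that for all $x\in V$ and $r>0$ there is $\varphi\colon V\to[0,1]$ with $\varphi=1$ on $B(x,r)$, $\varphi=0$ off $B(x,2r)$, and $\cE(\varphi)\leq C_0$.

Moreover, for each $\epsilon>0$ there is $\delta\in(0,1/2)$ such that, if $\delta r\geq4s$, there is $\chi\colon V\to[0,1]$ with $\chi=1$ on $B(x,2\delta r)$, $\chi=0$ off $B(x,r)$, and $\cE(\chi)\leq\epsilon$.
\end{lemma}
\begin{proof}
Let $\rho$ be admissible for $\Gamma(x,r)$ with $\sum\rho^n\leq K+1$. Every path in $V$ can be completed to a curve lying within $2L\cdot4s$ of its vertices. Define $\nu$ by $\nu(v)^{1/n}=\sum_{u\in B(v,9Ls)}\rho(u)$. Then $\nu(V)\lesssim1$, and every path from $B(x,r)$ to $V\setminus B(x,2r)$ has $\nu$-length at least $1$. Take $\varphi=(1-h)_+$, where $h$ is the $\nu$-length distance from $B(x,r)$.

For $\chi$, average the $k$ cutoffs with inner radii $4^i\cdot2\delta r$, $0\leq i<k$, where $\delta=4^{-k}$. They vary on disjoint sets of edges, so $\cE(\chi)\leq C_0k^{1-n}$.
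\end{proof}

\section{Tame functions and lower bounds for energy}\label{sec:tame}

\subsection{Tame functions}
We isolate two properties of $n$-harmonic functions: a maximum principle and a Caccioppoli inequality.

\begin{definition}\label{def:tame}
A function $f\colon V\to\R$ is \emph{$R$-tame} if the following hold for every $x\in V$.
\begin{enumerate}
\item[(T1)] Neither the component of $x$ in $\{f\geq f(x)\}$ nor the component of $x$ in $\{f\leq f(x)\}$ is contained in $B(x,R)$.
\item[(T2)] $\mu_f(B(x,r))\leq C_0\osc(f,B(x,3r))^n$ whenever $20s\leq r\leq R$.
\end{enumerate}
\end{definition}

If $f$ is $R$-tame, then so is $af+b$ for all $a,b\in\R$.

\begin{lemma}\label{lem:approx}
Let $10^4s\leq\tau\leq r\leq1/4$, and let $\theta\colon X\to\R$ be $1$-Lipschitz and vanish outside $B_X(z,r)$. There is a $(\tau/100)$-tame function $\psi$ that vanishes wherever $\theta$ does and satisfies $|\psi-\theta|\leq\tau$ on $V$ and $\cE(\psi)\lesssim\tau^n(r/\tau)^\beta$.
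\end{lemma}
\begin{proof}
Put $R=\tau/100$. For $k\in\Z$, let $P_k$ be the union, over all $v\in V$ with $|\theta(v)-k\tau|\leq\tau/10$, of the component of $v$ in $B(v,10R)$. We call the $P_k$ \emph{plates}. Note that $P_0\neq\emptyset$, and that each point of a plate lies in a connected subset of that plate of diameter at least $9R$. Since $|\theta-k\tau|\leq\tau/5$ on $P_k$, distinct plates are at distance at least $60R$.

Let $\psi$ minimize $\cE$ among the functions equal to $k\tau$ on $P_k$ for every $k$. At a vertex $v$ outside the plates,
\[
\sum_{u\sim v}|\psi(u)-\psi(v)|^{n-2}(\psi(u)-\psi(v))=0.
\]
So if such a vertex is a local extremum, all its neighbors have the same value. It follows that each component of a superlevel or sublevel set of $\psi$ meets a plate. This gives (T1).

On a component of the complement of the plates, $\theta$ stays in a single interval $(k\tau,(k+1)\tau)$, and only $P_k$ and $P_{k+1}$ can be adjacent to that component. The maximum principle gives $k\tau\leq\psi\leq(k+1)\tau$ there. Hence $|\psi-\theta|\leq\tau$ everywhere.

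For (T2), let $20s\leq t\leq R$. The ball $B(x,3t)$ meets at most one plate. Let $a$ be the value of $\psi$ on that plate, or $a=\psi(x)$ if there is none. Put $\omega=\osc(\psi,B(x,3t))$, and let $\varphi$ be the cutoff of Lemma \ref{lem:cutoff} for $B(x,t+4s)$. Define $\psi'$ on $B(x,3t)$ as the median of the three functions
\[
a-\omega(1-\varphi),\qquad \psi,\qquad a+\omega(1-\varphi),
\]
and let $\psi'=\psi$ elsewhere. Then $\psi'=\psi$ on the plates and wherever $\varphi=0$. On each edge, the increment of $\psi'$ is bounded by the larger of the increments of $\psi$ and $\omega\varphi$. On edges meeting $B(x,t)$ it is zero. Therefore
\[
\cE(\psi)\leq\cE(\psi')\leq\cE(\psi)-\mu_\psi(B(x,t))+\omega^n\cE(\varphi),
\]
which is (T2). Finally, cover the support of $\mu_\psi$ by $\lesssim(r/\tau)^\beta$ balls of radius $R$ and apply (T2) to bound $\cE(\psi)$.
\end{proof}

\subsection{A degree argument}
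Let $\Omega=(0,1)\times(-\frac12,\frac12)^{n-1}$. The next lemma provides transverse coordinates on a tube joining two given points.

\begin{lemma}\label{lem:tube}
There is $r_*\in(0,\frac1{32L})$, and for each $\eta\in(0,1)$ there is $M_\eta\geq1$, with the following property. Let $r\leq2r_*$, and let $x_0,x_1\in X$ be within distance $r$ of $x$. Then there is an $(M_\eta/r)$-Lipschitz map $\theta\colon X\to\R^{n-1}$, vanishing outside $B_X(x,4Lr)$, such that the image of $B_X(x,4Lr)$ under a continuous map $(g,\theta')\colon X\to\R\times\R^{n-1}$ contains $\Omega$ whenever
\[
g\leq0\text{ on }B_X(x_0,\eta r),\qquad g\geq1\text{ on }B_X(x_1,\eta r),\qquad|\theta'-\theta|\leq\tfrac14.
\]
\end{lemma}
\begin{proof}
We may assume $d(x_0,x_1)\geq\eta r$, as otherwise there is no such $g$. Homology is taken with $\Z/2$ coefficients. Suppose that $Z$ is compact, $\zeta\in H_n(Z)$, $W\subset Z$ is open, $F\colon\overline W\to\R^n$ is continuous, and $y\notin F(\partial W)$. The \emph{degree} of $F$ on $(W,\zeta)$ at $y$ is the image of $\zeta$ under
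\[
H_n(Z)\to H_n(Z,Z\setminus F^{-1}(y))\cong H_n(W,W\setminus F^{-1}(y))\to H_n(\R^n,\R^n\setminus \{y\})=\Z/2.
\]
It is natural in $(Z,\zeta)$. It does not change under deformations of $F$ and $y$ that keep $y\notin F(\partial W)$. If it is nonzero, then $y\in F(W)$.

\emph{The nerve.} Let $\sigma=c\eta r$, where $c$ is small in terms of the data. Choose a maximal $\sigma$-separated subset of $X$, and let $N$ be the nerve of the cover by the balls of radius $2\sigma$ about its points. We identify the vertices of $N$ with these points. The dimension of $N$ is bounded, and a partition of unity gives a map $p\colon X\to N$ that is $(C/\sigma)$-Lipschitz in barycentric coordinates.

If $r_*$ is small, linear local contractibility lets us extend the inclusion of the vertices, one skeleton at a time, to a map $q\colon N\to X$ that sends simplices to sets of diameter $\lesssim\sigma$. Then $q\circ p$ moves points by $\lesssim\sigma$. It follows that $\zeta=p_*[X]$ satisfies $q_*\zeta=[X]$. Indeed, represent $[X]$ by singular simplices of diameter at most $\sigma$, and build a chain homotopy between $q\circ p$ and the identity by induction on dimension, filling each small cycle in an $L$ times larger ball.

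Let $N''\subset N'$ be the subcomplexes spanned by the vertices in $B_X(x,3Lr)$ and in $B_X(x,4Lr)$, respectively. Then $N'$ is a neighborhood of $N''$ in $N$. For $j=0,1$, let $N_j$ be spanned by the vertices in $B_X(x_j,\eta r/3)$. If $c$ is small, then
\[
q^{-1}(B_X(x_j,\sigma))\subset N_j,\qquad p^{-1}(N_j)\subset B_X(x_j,\eta r),\qquad q^{-1}(B_X(x,2Lr))\subset N''.
\]
Let $g_N$ be the piecewise linear function that is $0$ at the vertices of $N_0$ and $1$ at all other vertices.

\emph{A tube with no estimates.} The points $x_0,x_1$ lie in one component of $B_X(x,2Lr)$. This component is a connected manifold, so it contains a chart, homeomorphic to $\R^n$, that contains both points. In this chart choose a thin closed box $[0,1]\times[-1,1]^{n-1}$ whose end $\{j\}\times[-1,1]^{n-1}$ lies in $B_X(x_j,\sigma)$ for $j=0,1$. Let $T$ be its interior and $(t,\theta_0)$ its coordinates.

Put $W=q^{-1}(T)$, and choose a Lipschitz map $\vartheta\colon N'\to\R^{n-1}$ within $1/4$ of $\theta_0\circ q$ on $\overline W$. The map $(t,\theta_0)\circ q$ has degree $1$ on $(W,\zeta)$ at $(\frac12,0)$, and its linear homotopy to $(g_N,\vartheta)$ avoids this point on $\partial W$. Thus the pair $(W,\vartheta)$ has the following property:
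\begin{itemize}
\item[($*$)] $W\subset N''$ is open in $N'$, the map $\vartheta$ is Lipschitz, $\partial W\subset N_0\cup N_1\cup\{|\vartheta|\geq\frac34\}$, and $(g_N,\vartheta)$ has degree $1$ on $(W,\zeta)$ at $(\frac12,0)$.
\end{itemize}

\emph{Uniform estimates.} Property ($*$) refers only to the complex $N'$, its subcomplexes $N'',N_0,N_1$, and the coefficients on $N'$ of a simplicial cycle representing $\zeta$. The number of vertices of $N'$ is bounded in terms of $\eta$ and the data, and the coefficients lie in $\Z/2$. So there are only finitely many such configurations up to isomorphism. For each configuration that admits a pair satisfying ($*$), fix one pair once and for all. Replacing our pair by the fixed one, we may assume that the supremum and the Lipschitz constant of $\vartheta$ are bounded in terms of $\eta$ and the data.

Let $\theta=\vartheta\circ p$ on $p^{-1}(N'')\subset B_X(x,3Lr+2\sigma)$. Extend it to an $(M_\eta/r)$-Lipschitz map vanishing outside $B_X(x,4Lr)$. By naturality, $(g_N\circ p,\theta)$ has degree $1$ on $(p^{-1}(W),[X])$ at $(\frac12,0)$. On the boundary of $p^{-1}(W)$, its linear homotopy to $(g,\theta')$ avoids $\Omega$. Hence $(g,\theta')$ has degree $1$ at every point of $\Omega$.
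\end{proof}

For a map $\Phi\colon V\to\R^n$, let $P(v)$ be the smallest closed box with sides parallel to the axes that contains $\Phi(B(v,4s))$.

\begin{corollary}\label{cor:tube}
For each $\eta\in(0,1)$ there are $c_\eta,C_\eta>0$ with the following property. Let $x\in V$, $C_\eta s\leq r\leq2r_*$ and $x_0,x_1\in B(x,r)$. There are $c_\eta r$-tame functions $\psi_2,\dots,\psi_n$, vanishing outside $B(x,4Lr)$ and with $\cE(\psi_j)\leq C_\eta$, such that if $f\leq0$ on $B(x_0,\eta r)$, $f\geq1$ on $B(x_1,\eta r)$, and $\Phi=(f,\psi_2,\dots,\psi_n)$, then
\begin{enumerate}[(a)]
\item the boxes $P(v)$, $v\in B(x,5Lr)$, cover $\Omega$, and
\item $\sum_{v\in S}|P(v)|\leq C_\eta\,\mu_f(S)^{1/n}$ for every $S\subset V$.
\end{enumerate}
In particular, $\mu_f(B(x,5Lr))\geq C_\eta^{-n}$.
\end{corollary}
\begin{proof}
Take $\theta$ from Lemma \ref{lem:tube} with $\eta/2$ in place of $\eta$. Approximate its coordinates within $1/8$ by tame functions $\psi_j$, using Lemma \ref{lem:approx}. Extend $\Phi$ to $X$ by a partition of unity subordinate to the balls $B_X(v,2s)$. The extension maps $B_X(v,s)$ into $P(v)$, and it satisfies the hypotheses of Lemma \ref{lem:tube} if $r/s$ is large. This gives (a). For (b), apply H\"older's inequality to the bound $|P(v)|\leq2^n\mu_f(v)^{1/n}\prod_j\mu_{\psi_j}(v)^{1/n}$.
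\end{proof}

\subsection{Joining connected sets}
Put $\lambda=100L$. We pass from balls to connected sets by a chaining argument of Bonk and Kleiner \cite{BK05}; see also \cite{BoK,MS}.

\begin{lemma}\label{lem:loewner}
For each $\Lambda\geq1$ there is $C_\Lambda$ with the following property. Let $x\in V$ and $r\leq r_*$, and let $E,E'\subset V$ be connected sets of diameter at least $r/\Lambda$ that meet $B(x,r)$. For every measure $\nu$ on $V$, some path in $B(x,\lambda r)$ from $E$ to $E'$ has $\nu$-length at most $C_\Lambda\nu(B(x,\lambda r))^{1/n}$.

In particular, if $f\leq a$ on $E$ and $f\geq b$ on $E'$, then $b-a\leq C_\Lambda\mu_f(B(x,\lambda r))^{1/n}$.
\end{lemma}
\begin{proof}
Write $\ell_0=\nu(B(x,\lambda r))^{1/n}$, and let $\eta$ be small in terms of $\Lambda$.

\emph{Step 1.} If $r/s$ is large in terms of $\eta$ and $x_0,x_1\in B(x,2r)$, then some path in $B(x,\lambda r)$ from $B(x_0,\eta r)$ to $B(x_1,\eta r)$ has $\nu$-length at most $C'_\eta\ell_0$.

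To see this, let $h$ be the $\nu$-length distance from $B(x_0,\eta r)$ along paths in $B(x,20Lr)$, with $h=\infty$ where there is no such path. Its minimum $\ell$ on $B(x_1,\eta r)$ is finite. If $\ell>0$, then $f=\min(1,h/\ell)$ satisfies $\mu_f(B(x,10Lr))\lesssim(\ell_0/\ell)^n$. Now apply Corollary \ref{cor:tube} with $2r$ and $\eta/2$.

\emph{Step 2.} If $r/s$ is bounded in terms of $\eta$, then any simple path from $E$ to $E'$ in $B(x,10Lr)$ will do, because it has boundedly many edges. We argue by induction on the integer part of $\log_2(r/s)$.

Call $z\in B(x,2r)$ \emph{heavy} if $\nu(B(z,\lambda\eta r))^{1/n}>\ell_0/10$. The heavy points are covered by $10^n$ balls of radius $2\lambda\eta r$. Each of $E$ and $E'$ contains a connected subset of $B(x,2r)$ of diameter at least $r/(3\Lambda)$. Since $\eta$ is small, there are points $x_0\in E$ and $x_1\in E'$ of $B(x,2r)$ that are not heavy and satisfy $d(x_0,x_1)\geq3\eta r$.

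Let $\gamma$ be the path from Step 1. Its diameter is at least $\eta r$. Apply the inductive hypothesis to $E$ and $\gamma$ in $B(x_0,\eta r)$, and to $\gamma$ and $E'$ in $B(x_1,\eta r)$. The union of $\gamma$ and the two new paths contains a path from $E$ to $E'$ of $\nu$-length at most $(C'_\eta+2C_\Lambda/10)\ell_0$. This closes the induction if $C_\Lambda\geq2C'_\eta$.
\end{proof}

\begin{lemma}\label{lem:osc}
There is a constant $T$ such that the following hold for every $R$-tame function $f$ with $R\leq r_*$ and every $x\in V$.
\begin{enumerate}[(a)]
\item If $r\leq\min(\Lambda R,r_*)$, then $\osc(f,B(x,r))\leq C_\Lambda\mu_f(B(x,\lambda r))^{1/n}$.
\item If $20s\leq r\leq R/T$, then $\osc(f,B(x,r))\leq\frac12\osc(f,B(x,Tr))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the minimum and maximum of $f$ on $B(x,r)$ are $0$ and $1$. By (T1), there are connected sets $E\subset\{f\leq0\}$ and $E'\subset\{f\geq1\}$ that meet $B(x,r)$, have diameter at least $R$, and are not contained in $B(x,R-r)$. Part (a) follows from Lemma \ref{lem:loewner}.

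For (b), take a small $\epsilon$, let $\delta$ be as in Lemma \ref{lem:cutoff}, and suppose that $r/\delta\leq t\leq Tr/(6\lambda)$. Both $E$ and $E'$ contain paths of diameter at least $t$ that meet $B(x,2t)$ and avoid $B(x,t)$. Let $\chi$ be the second function of Lemma \ref{lem:cutoff} for $B(x,t)$. Then $f'=\min(f_+,1-\chi)$ equals $0$ and $1$ on these two paths and vanishes on $B(x,2\delta t)$. By Lemma \ref{lem:loewner},
\[
1\lesssim\mu_{f'}(B(x,2\lambda t))\leq\mu_f\big(B(x,2\lambda t)\setminus B(x,\delta t)\big)+\epsilon.
\]
Fix $\epsilon$ so small that it can be absorbed. For large $T$ there are $\gtrsim\log T$ disjoint annuli of this form. By (T2),
\[
\log T\lesssim\mu_f(B(x,Tr/3))\lesssim\osc(f,B(x,Tr))^n.
\]
Now take $T$ large.
\end{proof}

\section{Charts adapted to a tame function}\label{sec:charts}

This section contains the main step of the proof.

\begin{proposition}\label{prop:chart}
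For each $D_0\geq1$ there are $c_1\in(0,1)$ and $C_1$ with the following property. Let $f$ be $R$-tame with $R\leq r_*$, let $z\in V$ and $C_1s\leq\rho\leq R/4$, and suppose that
\begin{equation}\label{eq:D0}
0<\mu_f(B(z,4\lambda\rho))\leq D_0\,\mu_f(B(z,\rho)).
\end{equation}
Then there are $c_1\rho$-tame functions $\psi_2,\dots,\psi_n$ vanishing outside $B(z,\lambda\rho)$, and a set $S\subset B(z,\lambda\rho)$, with
\[
\cE(\psi_j)\leq C_1\mu_f(B(z,\rho)),\qquad\mu_f(S)\geq c_1\mu_f(B(z,\rho)),
\]
such that for each $v\in S$, all but at most $C_1$ of the dyadic numbers $r\in[C_1s,\rho]$ satisfy both of the following.
\begin{enumerate}[(a)]
\item For every connected $E\subset B(v,10r)$ with $\diam E\geq r/2$,
\[
\osc(f,E)^n+\sum_j\osc(\psi_j,E)^n\geq c_1\mu_f(B(v,10r)).
\]
\item For every $x\in B(v,7r)$, we have $\mu_f(B(x,r))\geq c_1\mu_f(B(v,10r))$.
\end{enumerate}
\end{proposition}

\begin{proof}
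In this proof, constants may also depend on $D_0$.

\emph{The map.} Put $U=B(z,4\lambda\rho)$. By (T2), $f$ is not constant on $B(z,3\rho)$. The statement is homogeneous, so we may assume that its minimum and maximum on this ball are $f(x_0)=-1$ and $f(x_1)=2$. By (T2), Lemma \ref{lem:osc}(a) and \eqref{eq:D0},
\[
\mu_f(B(z,\rho))\approx\mu_f(U)\approx1,\qquad\osc(f,B(z,4\rho))\lesssim1.
\]
Iterating Lemma \ref{lem:osc}(b), we find a constant $\eta$ such that $f\leq0$ on $B(x_0,3\eta\rho)$ and $f\geq1$ on $B(x_1,3\eta\rho)$. Let $\Phi=(f,\psi_2,\dots,\psi_n)$ be given by Corollary \ref{cor:tube} for $B(z,3\rho)$. Let $\nu$ be the restriction of $\mu_f+\sum_j\mu_{\psi_j}$ to $U$, and let $\pi=\Phi_*\nu$. This is a measure on $\R^n$ of mass $\lesssim1$.

\emph{Good values.} Write $I(y,t)$ for the closed cube of center $y$ and side $2t$. By the Hardy--Littlewood inequality, there is a constant $A$ such that the set
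\[
G=\{y\in\R^n:\pi(I(y,t))\leq At^n\text{ for all }t>0\}
\]
satisfies $|\R^n\setminus G|\leq1/4$. Let $\epsilon\in(0,1/2)$ be a constant, to be fixed at the end. Call a dyadic number $t$ \emph{exceptional} for $y\in G$ if some point of $I(y,t)$ has distance more than $\epsilon t$ from $G$. If $t$ is not exceptional for $y$, then
\begin{equation}\label{eq:density}
\pi(I(y',t'))\leq A(2t')^n\qquad\text{for all }y'\in I(y,t)\text{ and }t'\geq\epsilon t.
\end{equation}

Let $Z_t=\{w:\epsilon t/2\leq\dist(w,G)\leq2t\}$. If $t$ is exceptional for $y$, then $Z_t\cap I(y,2t)$ contains a cube of side $\epsilon t$. By Fubini's theorem, the set of such $y$ has measure at most $(4/\epsilon)^n|Z_t|$. The sets $Z_t$ lie in $\R^n\setminus G$, and each point belongs to $\lesssim\log(1/\epsilon)$ of them. Therefore
\[
\int_G\#\{t:t\text{ is exceptional for }y\}\,dy\lesssim\epsilon^{-n}\log(1/\epsilon).
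\]
So there is a set $G'\subset G\cap\Omega$ with $|G'|\geq1/2$, each point of which has at most $N_\epsilon$ exceptional numbers. Here $N_\epsilon$ depends only on $n$ and $\epsilon$.

Let $S$ be the set of $v\in B(z,\lambda\rho)$ such that $P(v)$ has positive volume and meets $G'$. These boxes cover almost all of $G'$, so Corollary \ref{cor:tube} gives $\mu_f(S)\gtrsim1$.

\emph{Good radii.} Fix $v\in S$ and $y\in P(v)\cap G'$. Discarding boundedly many radii, we consider only dyadic $r\in[C_1s,c\rho]$, where $c$ is so small that all coordinates of $\Phi$ are $10r$-tame and $B(v,20\lambda r)\subset U$. Let $t=t(r)$ be the dyadic number with
\[
t/2<\diam\Phi(B(v,10r))\leq t.
\]
Since $y\in P(v)$, we have $\Phi(B(v,10r))\subset I(y,t)$. As $y\in G$, it follows that
\begin{equation}\label{eq:upper}
\mu_f(B(v,10r))\leq At^n.
\end{equation}
By Lemma \ref{lem:osc}(b), applied to each coordinate, each value of $t$ arises from boundedly many $r$. After discarding $\lesssim N_\epsilon$ further radii, we may therefore assume \eqref{eq:density}. The constants in the next two claims do not depend on $\epsilon$.

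\begin{claim}\label{claim:light}
There is a constant $\epsilon_1>0$ such that, if $\epsilon\leq\epsilon_1$, then every connected $E\subset B(v,10r)$ with $\diam E\geq r/(2\lambda^2)$ satisfies $\diam\Phi(E)\geq\epsilon_1t$.
\end{claim}
\begin{proof}
Suppose that $\diam\Phi(E)<\epsilon_1t$, and pick $y'\in\Phi(E)$. At some point of $B(v,10r)$, some coordinate of $\Phi-y'$ exceeds $t/4$ in absolute value. By (T1), this point lies in a connected set $E'$ of diameter at least $r$ on which $|\Phi-y'|>t/4$.

Let $g$ be the logarithm of the truncation of $|\Phi-y'|$ to the interval $[\epsilon_1t,t/4]$. Lemma \ref{lem:loewner}, applied to $E$ and $E'$, gives
\[
\Big(\log\frac1{4\epsilon_1}\Big)^n\lesssim\mu_g(B(v,10\lambda r)).
\]
Consider an edge $uu'$, labeled so that $|\Phi(u)-y'|\leq|\Phi(u')-y'|$. Then $g(u)=g(u')$ unless $\Phi(u)\in I(y',t)$, and in any case
\[
|g(u)-g(u')|\leq\frac{|\Phi(u)-\Phi(u')|}{\max(\epsilon_1t,|\Phi(u)-y'|)}.
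\]
Summing over edges and using \eqref{eq:density} on dyadic shells about $y'$, we get
\[
\mu_g(B(v,10\lambda r))\leq2\int_{I(y',t)}\frac{d\pi(w)}{\max(\epsilon_1t,|w-y'|)^n}\lesssim\log\frac1{\epsilon_1}.
\]
Since $n\geq2$, the two estimates are incompatible if $\epsilon_1$ is small.
\end{proof}

\begin{claim}\label{claim:open}
If $\epsilon$ is small enough, then $\mu_f(B(x,r))\gtrsim t^n$ for every $x\in B(v,7r)$.
\end{claim}
\begin{proof}
Put $B'=B(x,r/\lambda)$. The ball $B(x,r/\lambda^2)$ contains a path of diameter at least $r/(2\lambda^2)$. By Claim \ref{claim:light}, some coordinate of $\Phi$ oscillates by at least $\epsilon_1t$ on it. Lemma \ref{lem:osc}(a) then gives $\nu(B')\gtrsim t^n$.

Let $t'=\max(\osc(f,B'),\epsilon t)\leq t$. The set $\Phi(B')$ lies in the intersection of $I(y,t)$ with a slab of width $t'$. It is therefore covered by $\lesssim(t/t')^{n-1}$ cubes $I(y',t')$ with $y'\in I(y,t)$. By \eqref{eq:density}, $\nu(B')\lesssim t't^{n-1}$.

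Thus $t'\geq c_2t$ for a constant $c_2$ independent of $\epsilon$. If $\epsilon<c_2$, this means that $\osc(f,B')\geq c_2t$. Apply Lemma \ref{lem:osc}(a) once more.
\end{proof}

Fix $\epsilon$ so that both claims hold. Together with \eqref{eq:upper}, they give (a) and (b).
\end{proof}

\section{Dominating the energy of a tame function}\label{sec:dominate}

For a measure $\nu$ on $V$ and an exponent $\alpha$, define
\[
\nu^*(y,r)=\sum_{v\in V}\nu(v)\Big(1+\frac{d(y,v)}r\Big)^{-\alpha}.
\]
Call $g$ a \emph{$K_1$-bump of scale $R_g$} if $R_g\geq100s$, the function $g$ is $R_g$-tame, and $g$ vanishes outside some ball $B(x_g,K_1R_g)$. We regard the scale as part of the bump.

\begin{proposition}\label{prop:dominate}
There are constants $\alpha$, $M$ and $K_1\geq2000$ with the following property. If $f$ is $R$-tame and $Ms\leq R\leq r_*$, then there is a finite family $\cC(f)$ of $K_1$-bumps, of scales at most $R/2$, such that the following hold for all $y\in V$.
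\begin{enumerate}[(a)]
\item If $r\in[Ms,R]$ is dyadic and $E\ni y$ is connected with $\diam E\geq r$, then
\[
\mu_f^*(y,r)\leq K_1\Big(\osc(f,E)^n+\sum_{g\in\cC(f)}\osc(g,E)^n\Big).
\]
\item For every $r>0$,
\[
\sum_{g\in\cC(f),\ R_g<r}\mu_g^*(y,r)\leq K_1\,\mu_f^*(y,r).
\]
\end{enumerate}
\end{proposition}

The proof occupies this section. The constants are chosen in the following order: $D_0$; then $c_1$ and $C_1$; then $D$; then the ratio $\kappa$; then $\alpha$; and last $M$ and $K_1$. We take $M$ large enough for every application of Lemma \ref{lem:approx} and Proposition \ref{prop:chart} below.

\subsection{Cells}
For each dyadic $r$, choose a maximal $r$-separated set $V_r\subset V$. A \emph{cell} of radius $r$ is a pair $B=(x,r)$ with $x\in V_r$. Assign to it a \emph{parent} $B^1=(x^1,2r)$ with $d(x,x^1)<2r$, and write $B=B^0,B^1,B^2,\dots$ for its ancestors. We write $B\leq B'$ if $B'=B^i$ for some $i\geq0$. A cell has $\lesssim2^{i\beta}$ descendants in generation $i$. Put
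\[
m(B)=\mu_f(B(x,4r)).
\]
Given $D\geq1$, call $B$ \emph{balanced} if $m(B)>0$ and $m(B^1)\leq Dm(B)$. It is important that $D_0$ in the next lemma does not depend on $D$.

\begin{lemma}\label{lem:select}
There is a constant $D_0$, and for each $D$ there is $\kappa>0$, with the following property. If $B=(x,r)$ is balanced and $\rho=\kappa r$, then there is $z\in V$ such that $B(z,4\lambda\rho)\subset B(x,5r)$, inequality \eqref{eq:D0} holds, and $\kappa^\beta m(B)\lesssim\mu_f(B(z,\rho))\leq Dm(B)$.
\end{lemma}
\begin{proof}
Take $\kappa\leq1/(8\lambda)$. Let $z$ maximize, over $B(x,5r)$, the function
\[
F(z)=\mu_f(B(z,\rho))\exp\big(-(d(z,x)-4r)_+/\rho\big).
\]
Covering $B(x,4r)$ by balls of radius $\rho$ shows that $F(z)\gtrsim\kappa^\beta m(B)$. On the other hand, $\mu_f(B(x,6r))\leq m(B^1)\leq Dm(B)$. So $F\leq De^{-1/(2\kappa)}m(B)$ outside $B(x,9r/2)$, and for small $\kappa$ this forces $z\in B(x,9r/2)$. By maximality, $\mu_f(B(z',\rho))\leq e^{4\lambda}\mu_f(B(z,\rho))$ for all $z'\in B(z,4\lambda\rho)$. Cover $B(z,4\lambda\rho)$ by boundedly many such balls.
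\end{proof}

Let $c_1,C_1$ be the constants of Proposition \ref{prop:chart} for this $D_0$. Fix $D\geq1/c_1$ that is at least twice the largest possible number of children of a cell, and fix the corresponding $\kappa$.

\subsection{The stopping rule}
We examine the cells with radii in $[Ms,R]$ in order of decreasing radius, and collect some \emph{chart functions} along the way. Declare $B=(x,r)$ \emph{good} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] Every connected $E\subset B(x,2r)$ with $\diam E\geq r/2$ satisfies
\[
\osc(f,E)^n+\sum_\psi\osc(\psi,E)^n\geq c_1m(B),
\]
where $\psi$ runs over the chart functions collected at larger radii.
\item[(G2)] Every child $B'$ of $B$ satisfies $m(B')\geq c_1m(B)$.
\end{enumerate}
Otherwise $B$ is \emph{bad}. If $B$ is bad and balanced, apply Lemma \ref{lem:select} and Proposition \ref{prop:chart}, and add the resulting $\psi_2,\dots,\psi_n$ to the collection. They have energy $\lesssim m(B)$. We also obtain a set $S_B\subset B(x,5r)$ with $\mu_f(S_B)\gtrsim m(B)$. Finally, declare all cells of radius greater than $R$ bad, without attaching any functions to them.

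\begin{lemma}\label{lem:carleson}
If $B_0=(x_0,t)$ is a cell with $Ms\leq t\leq R$, then the bad cells $B\leq B_0$ of radius at least $Ms$ satisfy
\[
\Sigma:=\sum_Bm(B)\lesssim\mu_f(B(x_0,6t)).
\]
\end{lemma}
\begin{proof}
We first show that the sets $S_B$ have bounded overlap. Given $v$, let $B$ be a cell of largest radius $r$ with $v\in S_B$. For all but boundedly many dyadic $r'\in[Ms,r)$, conclusions (a) and (b) of Proposition \ref{prop:chart} hold at $v$ and $r'$. For such $r'$, they imply (G1) and (G2) for every cell $(x',r')$ with $d(x',v)\leq5r'$. So $v\in S_{B'}$ is possible for only boundedly many radii, and for boundedly many cells $B'$ of each radius.

If $B\leq B_0$, then $S_B\subset B(x_0,6t)$. Hence the balanced cells contribute $\lesssim\mu_f(B(x_0,6t))$ to $\Sigma$.

Now suppose that $B\neq B_0$ occurs in the sum, has $m(B)>0$, and is not balanced. Then $m(B)<m(B^1)/D\leq c_1m(B^1)$. Thus $B^1$ violates (G2), so it also occurs in the sum. By the choice of $D$, these cells contribute at most $\Sigma/2$. Since $\Sigma$ is finite and $m(B_0)\leq\mu_f(B(x_0,6t))$, the lemma follows.
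\end{proof}

\subsection{Proof of Proposition \ref{prop:dominate}}
Fix $\alpha\geq\beta+1$ with $2^\alpha\geq2/c_1$. For each cell $B=(x,r)$ with $r\in[Ms,R]$, put
\[
b(B)=\sum_{i\geq0,\ B^i\text{ bad}}2^{-i\alpha}m(B^i).
\]
For each $z$ in a maximal $(r/10)$-separated subset of $B(x,2r)$, apply Lemma \ref{lem:approx} to $(r-d(z,\cdot))_+$ with $\tau=r/20$, and multiply the result by $b(B)^{1/n}/r$. This gives boundedly many functions $g$, each of energy $\lesssim b(B)$, such that
\begin{equation}\label{eq:bumps}
\sum_g\osc(g,E)^n\geq5^{-n}b(B)\qquad\text{if }E\subset B(x,2r)\text{ and }\diam E\geq r/2.
\end{equation}

Let $\cC(f)$ consist of all these functions and all the chart functions. Each member is attached to a cell $B=(x,r)$. It is tame at a scale $R_g\leq r/2$ with $R_g\approx r$, and it vanishes outside $B(x,5r)$. So it is a $K_1$-bump if $K_1$ is large. Since $b(B)\geq m(B)$ for bad $B$, the members attached to $B$ have total energy $\lesssim b(B)$.

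\emph{Proof of \textup{(a)}.} Choose a cell $B=(x,r)$ with $d(x,y)<r$. Then
\[
\mu_f^*(y,r)\lesssim\sum_{j\geq0}2^{-j\alpha}m(B^j).
\]
Given $j$, suppose that $i\leq j$ is the largest index for which $B^i$ is bad. By (G2), $m(B^j)\leq c_1^{i-j}m(B^i)$, and so
\[
2^{-j\alpha}m(B^j)\leq2^{i-j}\,2^{-i\alpha}m(B^i).
\]
If there is no such $i$, then $B$ is good and $2^{-j\alpha}m(B^j)\leq2^{-j}m(B)$. Summing over $j$ gives $\mu_f^*(y,r)\lesssim b(B)$ if $B$ is bad, and $\mu_f^*(y,r)\lesssim b(B)+m(B)$ if $B$ is good. The set $E$ contains a path in $B(x,2r)$ of diameter at least $r/2$. Apply \eqref{eq:bumps} and (G1) to this path.

\emph{Proof of \textup{(b)}.} Put $w(v)=(1+d(y,v)/r)^{-\alpha}$. We may assume that some member of $\cC(f)$ has $R_g<r$. Let $t$ be the largest radius of a cell to which such a member is attached. Then $Ms\leq t\leq R$ and $t\lesssim r$.

Fix a cell $B_0=(x_0,t)$. Since $\alpha>\beta$, exchanging the order of summation and using Lemma \ref{lem:carleson} gives
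\[
\sum_{B\leq B_0}b(B)\lesssim\sum_{B\leq B_0,\ B\text{ bad}}m(B)+\sum_{j\geq1}2^{-j\alpha}m(B_0^j)\lesssim\mu_f^*(x_0,t),
\]
where only cells of radius at least $Ms$ are counted. The energy measures of the members attached to these cells are carried by $B(x_0,6t)$, on which $w\approx w(x_0)$. So the left side of (b) is at most a constant times
\[
\sum_{x_0\in V_t}w(x_0)\mu_f^*(x_0,t)=\sum_{v\in V}\mu_f(v)\sum_{x_0\in V_t}w(x_0)\Big(1+\frac{d(x_0,v)}t\Big)^{-\alpha}.
\]

It remains to show that the inner sum is $\lesssim w(v)$. If $d(y,v)\leq r$ or $d(y,x_0)\geq d(y,v)/2$, then $w(x_0)\lesssim w(v)$, and the second factor has bounded sum over $V_t$. In the remaining terms, $d(x_0,v)\geq d(y,v)/2\geq r/2$, so the second factor is $\lesssim(t/r)^\alpha w(v)$. Since $\sum_{V_t}w(x_0)\lesssim(1+r/t)^\beta$ and $t\lesssim r$, these terms also contribute $\lesssim w(v)$. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:kleiner}}\label{sec:proof}

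\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (i)$\Rightarrow$(ii) is \cite[Theorem 2.6]{BoK}.

Assume (ii). If $r\lesssim s$, the bound in (iii) follows from doubling. Otherwise, we may assume that $\Gamma(x,r)$ is not empty. Use doubling and linear local contractibility to cover each of the spheres $\{d(x,\cdot)=r\}$ and $\{d(x,\cdot)=2r\}$ by boundedly many continua that meet it and have diameters between $cr$ and $r/4$. Every curve in $\Gamma(x,r)$ joins a continuum of the first cover to one of the second, and each such pair has $\Delta\geq1$. Subadditivity of modulus gives (iii).

Now assume (iii), and return to the setting of subsection \ref{subsec:graphs}.

\emph{The family of functions.} Put $R_0=r_*/(2K_1)$. By Lemma \ref{lem:approx}, there is a nonconstant $K_1$-bump $f_0$ of scale $R_0$. We form a tree $\cF$ of bumps with root $f_0$. If $f\in\cF$ has scale $R_f\geq Ms$, its children are the functions
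\[
(2K_1)^{-1/n}g,\qquad g\in\cC(f).
\]
Otherwise it has no children. Scales decrease by a factor of at least $2$ in each generation, so $\cF$ is finite. Define
\[
\mu_s=\sum_{f\in\cF}\mu_f,\qquad\delta(E)=\Big(\sum_{f\in\cF}\osc(f,E)^n\Big)^{1/n}.
\]
Multiplying all the functions by one constant, we may assume that $\mu_s(V)=1$.

\emph{Lower bound for $\delta$.} Let $r\in[Ms,R_0]$ be dyadic. Every $f\in\cF$ with $R_f<r$ has a parent. So Proposition \ref{prop:dominate}(b) gives
\[
\sum_{R_f<r}\mu_f^*(y,r)\leq\tfrac12\mu_s^*(y,r),\qquad\text{and hence}\qquad\mu_s^*(y,r)\leq2\sum_{R_f\geq r}\mu_f^*(y,r).
\]
Apply Proposition \ref{prop:dominate}(a) to each term of the last sum. We obtain
\begin{equation}\label{eq:lower}
\mu_s^*(y,r)\lesssim\delta(E)^n\qquad\text{for every connected }E\ni y\text{ with }\diam E\geq r.
\end{equation}
Changing $r$ by a bounded factor changes $\mu_s^*(y,r)$ by a bounded factor. So \eqref{eq:lower} holds for all $r\in[2Ms,1]$.

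\emph{Upper bound for $\delta$.} We claim that there is a constant $C_2\geq10$ such that
\begin{equation}\label{eq:upperdelta}
\delta(B(y,r))^n\lesssim\mu_s(B(y,C_2r))\qquad\text{for all }r>0.
\end{equation}
For the terms with $R_f\geq r$, this is Lemma \ref{lem:osc}(a). Suppose that $R_f<r$ and that $f$ is not identically zero on $B(y,r)$. Then $\mu_f$ is carried by $B(y,C_2r)$. Moreover, $f$ takes all its values in $B(x_f,2K_1R_f)$, so Lemma \ref{lem:osc}(a) with $\Lambda=2K_1$ gives $\osc(f,V)^n\lesssim\cE(f)$. This proves \eqref{eq:upperdelta}.

\emph{The metric.} For $2Ms\leq r\leq1/10$, there is a path from $y$ in $B(y,2r)$ of diameter at least $r$. By \eqref{eq:lower} and \eqref{eq:upperdelta},
\[
\mu_s(B(y,4C_2r))\lesssim\mu_s^*(y,r)\lesssim\mu_s(B(y,2C_2r)).
\]
Thus $\mu_s$ is doubling, with a uniform constant, at all radii larger than a fixed multiple of $s$.

Let $d_s(u,v)$ be the minimum of $\delta(\gamma)$ over all paths $\gamma$ from $u$ to $v$. Oscillation is subadditive under concatenation of paths, so $d_s$ satisfies the triangle inequality by Minkowski's inequality. Every path from $u$ to $v$ has diameter at least $d(u,v)$, and some such path lies in $B(u,10Ld(u,v))$. Hence \eqref{eq:lower}, \eqref{eq:upperdelta} and doubling give
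\begin{equation}\label{eq:ds}
d_s(u,v)^n\approx\mu_s(B(u,d(u,v)))
\end{equation}
whenever $d(u,v)$ is larger than a fixed multiple of $s$.

Finally, let $s\to0$ along a sequence for which $\mu_s$ converges weakly. The limit $\mu$ is a doubling probability measure on $X$. For $x\in X$ let $x_s$ be a nearest point of $V^s$, and put
\[
\hat d(x,y)=\limsup d_s(x_s,y_s)
\]
along this sequence. Then $\hat d$ is symmetric and satisfies the triangle inequality. By \eqref{eq:ds} and doubling, it satisfies \eqref{eq:DS} with $Q=n$; in particular it is a metric. By Lemma \ref{lem:DS}, $\hat d$ is Ahlfors $n$-regular and quasisymmetric to $d$, with constants depending only on the data. It is therefore linearly locally contractible, and it is $n$-Loewner by Theorem \ref{thm:semmes}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kleiner}]
We recall why an approximately self-similar closed manifold satisfies the hypotheses of Theorem \ref{thm:main}. Let $F$ be an $L_0$-bi-Lipschitz map of $(B_X(x,r),d/r)$ onto an open subset of $X$. It takes $(r/2)$-separated sets to $1/(2L_0)$-separated sets, which have bounded cardinality by compactness. So $X$ is doubling.

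By compactness again, there is $\delta>0$ such that every ball of radius $\delta$ contracts inside the concentric ball of radius $1/(2L_0)$. Apply this at $F(x)$. The image of the contraction is connected, contains $F(x)$, and misses the boundary of the open set $F(B_X(x,r/2))$. So it lies in that set. Pulling back by $F$, we see that $B_X(x,\delta r/L_0)$ contracts inside $B_X(x,r)$. Thus $X$ is linearly locally contractible.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

In this section, energies and $\nu$-lengths on a graph are defined as in subsection \ref{subsec:graphs}, with an exponent $p>1$ in place of $n$. Constants may depend on $p$ and $n$.

\subsection{The snowsphere}
Divide a square into $25$ equal squares, and replace the central one by the other five faces of a cube erected on it. This leaves $29$ squares. Start from the surface of the unit cube in $\R^3$ and apply this rule repeatedly to all squares, always building outward. The limit $Y$, with the Euclidean metric, is a topological $2$-sphere; see Meyer \cite{Me}.

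Each square of the $j$th surface gives rise to a \emph{$j$-tile} of $Y$, which is a copy of one fixed set scaled by $5^{-j}$. Tiles intersect as their squares do, and disjoint $j$-tiles are at distance $\gtrsim5^{-j}$. The $1$-skeleton $G_j$ of the $j$th surface lies in $Y$, and at most five tiles meet at each of its vertices. Up to similarity, only finitely many sets occur as the union of the tiles at a vertex. Hence $Y$ is approximately self-similar.

Let $S_k$ be the $1$-skeleton obtained from the square $[0,1]^2$ after $k$ steps. It is a planar graph, invariant under the eight symmetries of the square, and the part of $G_{j+k}$ in a $j$-tile is a copy of it. Let $M_k$ be the least $p$-energy of a function on $S_k$ that equals $0$ on the left side and $1$ on the right side. The next lemma uses the reflection method of Barlow--Bass \cite{BB} and Bourdon--Kleiner \cite{BoK}.

\begin{lemma}\label{lem:snow}
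The following hold for all $j,k\geq0$.
\begin{enumerate}[(a)]
\item There is a partition of unity $\{\varphi_a\}$ on $G_{j+k}$, indexed by the vertices $a$ of $G_j$, such that $\cE(\varphi_a)\lesssim M_k$ and $\varphi_a$ vanishes on each $j$-tile not containing $a$.
\item Let $\cT$ be a family of $j$-tiles, connected through common sides, and let $\nu$ be a measure on the vertices of $G_{j+k}$. Some connected subgraph of $G_{j+k}$ in $\bigcup\cT$ meets every side of every $T\in\cT$ and has total $\nu$-length $\lesssim M_k^{-1/p}\sum_{T\in\cT}\nu(T)^{1/p}$.
\item $M_k\approx\sigma(p)^{-k}$, where $\sigma$ is continuous and $5^p/27\leq\sigma(p)\leq5^{p-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The minimizer $h$ for $M_k$ is unique and takes values in $[0,1]$. So it is invariant under the reflection exchanging top and bottom, and it becomes $1-h$ under the reflection exchanging left and right. On a tile with corner $a$, let $\varphi_a$ be the product of the two copies of $h$ that equal $1$ on a side through $a$. By the symmetries, these definitions agree on common sides, and the four functions on a tile sum to $1$.

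(b) If $\nu'$ is any measure on $S_k$, then some path from left to right has $\nu'$-length $\lesssim(\nu'(S_k)/M_k)^{1/p}$. This follows by using the normalized, truncated $\nu'$-length distance from the left side as a competitor for $M_k$. Apply this with $(\nu')^{1/p}$ equal to the sum of the pullbacks of $\nu^{1/p}$ under the eight identifications of $S_k$ with each $T\in\cT$. Then $\nu'(S_k)^{1/p}\leq8\sum_T\nu(T)^{1/p}$.

The eight symmetric images of the resulting path have a connected union, because a path from left to right meets every path from top to bottom. Copy this union into each $T\in\cT$. Copies in adjacent tiles meet the common side in the same nonempty set. Their total $\nu$-length is at most the $\nu'$-length of the path.

(c) The constructions in (a) and (b) also apply inside one square. If $f$ is the minimizer on $S_j$, then $\sum_af(a)\varphi_a$ is a competitor on $S_{j+k}$. This gives $M_{j+k}\lesssim M_jM_k$.

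Conversely, let $\nu$ be the energy measure of the minimizer on $S_{j+k}$. Give each vertex of $S_j$ the total $\nu$-mass of the $j$-tiles containing it, and choose a short path from left to right in $S_j$ as above. The family $\cT$ of tiles meeting this path satisfies $\sum_{\cT}\nu(T)^{1/p}\lesssim(M_{j+k}/M_j)^{1/p}$. By (b), some path from left to right in $S_{j+k}$ has $\nu$-length $\lesssim(M_{j+k}/(M_jM_k))^{1/p}$. This length is at least $1$.

Thus $M_{j+k}\approx M_jM_k$, and Fekete's lemma gives $M_k\approx\sigma(p)^{-k}$. The graph $S_k$ has $\lesssim29^k$ edges. By H\"older's inequality, $\sigma(p)^{1/p}$ and $\sigma(p')^{1/p'}$ therefore differ by a factor of at most $29^{|1/p-1/p'|}$. So $\sigma$ is continuous.

The bottom side alone shows that $M_k\geq5^{(1-p)k}$, so $\sigma(p)\leq5^{p-1}$. For the other bound, let $\xi$ be the Euclidean coordinate running from left to right. It is constant on two of the $29$ squares of the first step. Define $h_0=\xi$ on $S_0$. Define $h_{k+1}$ to be constant on the tiles of those two squares, and to be a copy of $h_k/5$ plus a constant on each of the other $27$ tiles, in such a way that it agrees with $\xi$ on the boundary of each of the $29$ squares. These competitors give $M_k\lesssim(27/5^p)^k$.
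\end{proof}

\subsection{The product}
Let $m=n-2\geq1$. By Lemma \ref{lem:snow}(c) and the intermediate value theorem, there is $Q>m$ with $\sigma(Q)^{(Q-m)/m}=29$. From now on $p=Q$. Put $\ell=\sigma(Q)^{1/m}$. Then
\begin{equation}\label{eq:tune}
M_k\approx\ell^{-mk},\qquad\ell^{Q-m}=29,\qquad\ell>5,
\end{equation}
where the last inequality holds because $\ell^Q=29\,\sigma(Q)>5^Q$.

Let $Z$ be the flat torus $\R^m/\Z^m$, with its metric raised to the power $\log5/\log\ell<1$. Let $X=Y\times Z$, with the maximum metric $d$. It is approximately self-similar and homeomorphic to $S^2\times T^{n-2}$.

\begin{lemma}\label{lem:CLP}
$X$ has the CLP with exponent $Q$.
\end{lemma}
\begin{proof}
Let $Z_k\subset Z$ be the grid graph with $\lceil\ell^k\rceil^m$ vertices, and let $H_k$ be the Cartesian product of the graphs $G_k$ and $Z_k$. It approximates $X$ at mesh $s=5^{-k}$: every path in $H_k$ is within $Cs$ of a curve in $X$, and conversely. We prove Lemmas \ref{lem:cutoff} and \ref{lem:loewner} on $H_k$, with exponent $Q$, a suitable $\lambda$, and all $r\leq\diam X$. Both are trivial if $r\lesssim s$, so let $r\approx5^is$ with $i$ large.

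For the cutoff, multiply a sum of boundedly many functions $\varphi_a$ from Lemma \ref{lem:snow}(a) by a piecewise linear cutoff on the torus. By \eqref{eq:tune}, its energy is at most a constant times
\[
M_i\,\ell^{mi}+29^i\ell^{(m-Q)i}\approx1.
\]

Next we verify Step 1 in the proof of Lemma \ref{lem:loewner} for pairs of points that share a coordinate. Here constants may depend on $\eta$. Put $\nu_0=\nu(B(x,\lambda r))$.

Suppose that the $Z$-coordinates agree. Then $\gtrsim\ell^{mi}$ slices $G_k\times\{z\}$ pass within $\eta r$ of both points. One of them has mass $\lesssim\ell^{-mi}\nu_0\approx M_i\nu_0$ in $B(x,\lambda r)$. In that slice, apply Lemma \ref{lem:snow}(b) to a chain of boundedly many tiles, of diameter a small multiple of $\eta r$, joining the two $Y$-coordinates. This gives a path of $\nu$-length $\lesssim\nu_0^{1/Q}$.

Suppose that the $Y$-coordinates agree. Translates of a discretized segment in the slices $\{y\}\times Z_k$ give $\gtrsim29^i\ell^{(m-1)i}=\ell^{(Q-1)i}$ paths between the two small balls. They have bounded overlap, and each has $\lesssim\ell^i$ edges. One of them has mass $\lesssim\ell^{-(Q-1)i}\nu_0$, and by H\"older's inequality its $\nu$-length is $\lesssim\nu_0^{1/Q}$.

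Step 2 needs a small change. Choose points $(y_0,z_0)\in E$ and $(y_1,z_1)\in E'$ of $B(x,2r)$ that are not heavy, as before. The heavy points lie in at most $10^Q$ balls of radius $2\lambda\eta r$. If $\eta$ is small, we can choose $(y,z)\in B(x,2r)$ so that neither coordinate lies in the corresponding projection of any of these balls, $y$ is at least $3\eta r$ from $y_0$ and $y_1$, and $z$ is at least $3\eta r$ from $z_0$ and $z_1$. Then none of the five points
\[
(y_0,z_0),\quad(y,z_0),\quad(y,z),\quad(y_1,z),\quad(y_1,z_1)
\]
is heavy, and consecutive points share a coordinate and are at least $3\eta r$ apart. Use Step 1 four times, and use the inductive hypothesis at each of the five points. The total length is at most $(4C'_\eta+5C_\Lambda/10)\nu_0^{1/Q}$, and the induction closes.

The CLP now follows in the usual way. Let $\rho$ be admissible for $\Gamma(A,A')$ at a mesh comparable to $s$. Apply Lemma \ref{lem:loewner} to connected subsets of $H_k$ that follow $A$ and $A'$, with $\nu(v)=\sum_{d(u,v)\leq Cs}\rho(u)^Q$. Completing the resulting path to a curve from $A$ to $A'$, we bound $\sum\rho^Q$ below in terms of any upper bound for $\Delta$. For the upper bound on modulus, suppose that $\diam A\leq\diam A'$. Covering $A$ by balls of radius $\dist(A,A')/4$ and using the cutoffs gives a bound depending only on $\Delta$. Averaging nested cutoffs about $A$ gives a bound that tends to zero as $\Delta\to\infty$.
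\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Suppose that $X$ is quasisymmetric to a Loewner space. Its exponent must be $Q$, because the exponent of the CLP is unique. So there are a doubling measure $\mu$ and a metric $\hat d$ on $X$ satisfying \eqref{eq:DS}.

Let $\tau$ be the product of Lebesgue measure on $Z$ with the measure on $Y$ that gives each $k$-tile mass $29^{-k}$. By \eqref{eq:tune}, $\tau(B_X(x,5^{-k}))\approx\ell^{-Qk}$. Put
\[
g_k(x)=\left(\frac{\mu(B_X(x,5^{-k}))}{\tau(B_X(x,5^{-k}))}\right)^{1/Q}.
\]
Then \eqref{eq:DS} says that
\begin{equation}\label{eq:gk}
\hat d(x,x')\approx g_k(x)\,\ell^{-k}\qquad\text{when }d(x,x')\approx5^{-k}.
\end{equation}

Each coordinate circle in a slice $\{y\}\times Z$ has $\hat d$-diameter $\gtrsim1$. Divide it into $\lceil\ell^k\rceil$ equal arcs. The triangle inequality and \eqref{eq:gk} show that the mean of $g_k$ on the circle is $\gtrsim1$. Hence $\int g_k\,d\tau\gtrsim1$. On the other hand, $\int g_k^Q\,d\tau\lesssim\mu(X)$, so the $g_k$ are uniformly integrable. They converge almost everywhere to $w^{1/Q}$, where $w$ is the density of the absolutely continuous part of $\mu$ with respect to $\tau$. So $w>0$ on a set of positive measure.

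By the Lebesgue differentiation theorem, there is a point $x=(y,z)$ with $0<w(x)<\infty$ and
\[
|\mu-w(x)\tau|(B_X(x,r))=o(\tau(B_X(x,r)))\qquad\text{as }r\to0.
\]
Fix $j$. Let $e_k$ be a side of a $k$-tile containing $y$; it is a straight segment of length $5^{-k}$. For all large $k$, both $g_k$ and $g_{k+j}$ are within a factor $2$ of $w(x)^{1/Q}$ on $e_k\times\{z\}$. Divide this segment into $5^j$ equal pieces. The triangle inequality and \eqref{eq:gk} give
\[
\ell^{-k}\lesssim5^j\ell^{-k-j},
\]
with a constant independent of $j$. Since $\ell>5$, this is false for large $j$.

Thus $X$ is not quasisymmetric to a Loewner space. Finally, if $Q\leq n$, then the cutoffs in Lemma \ref{lem:CLP} would have bounded $n$-energy, and Theorem \ref{thm:main} would provide a Loewner metric. So $Q>n$.
\end{proof}

\end{document}
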